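\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\theoremstyle{remark}
\newtheorem{ques}[lemma]{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\sC}{\mathsf C}
\newcommand{\dd}{\mathrm d}
\newcommand{\dlog}{\mathrm{dlog}\,}
\newcommand{\loc}{\mathrm{loc}}
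\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}

\title{The rationality of the Baum--Bott residues\\ of an algebraic singular foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Baum and Bott conjectured in 1972 that the residues of a singular holomorphic foliation of codimension $q$ are rational in every degree $l\geq q+2$. We determine the exact range of rationality for the residue numbers of algebraic foliations. With no assumption on the singularities, a residue of degree $l\geq 2q+1$ takes rational values on all algebraic classes. In particular, the residues of top degree are rational as soon as the dimension of the leaves exceeds their codimension. For an arbitrary foliated vector bundle, the same holds from degree $2q+2$ on. Both bounds are optimal for every $q$. The proof is by reduction modulo $p$.
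\end{abstract}

\tableofcontents

\section*{Introduction}

Following Baum and Bott \cite{BB}, a singular foliation on a complex manifold $X$ of dimension $n$ is here a coherent subsheaf $\cF\subset T_X$, closed under the Lie bracket, whose normal sheaf $T_X/\cF$ is torsion free. Away from the singular set, its leaves have dimension $k$ and codimension $q=n-k$. Much of the recent work on singular foliations replaces $\cF$ by a resolution by vector bundles. Such a resolution carries a universal Lie $\infty$-algebroid \cite{LLS}, and Laurent-Gengoux and Louis \cite{LL} realize it as the tangent complex of a finite-dimensional higher holonomy groupoid.

The oldest invariants of this complex are its characteristic classes, which in high degree concentrate on the singular set. If $\varphi$ is a polynomial of degree $l>q$ in the Chern classes, then each compact connected component $Z$ of the singular set carries a \emph{residue}
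\[
\Res_\varphi(\cF,Z)\in H_{2n-2l}(Z;\C).
\]
For compact $X$, the residues add up to $\varphi(T_X/\cF)$. Their sum is thus a topological quantity, but each of them is defined through the differential geometry of the leaves.

\begin{ques}\label{q:1}
Assume that $\varphi$ has rational coefficients. Is $\Res_\varphi(\cF,Z)$ rational?
\end{ques}

For $l=q+1$ the answer is no, since the residue varies continuously with the foliation. Baum and Bott proved that it is rigid for $l\geq q+2$, and their \emph{Rationality Conjecture} \cite[p.~287]{BB} predicts a positive answer in that range. Suwa \cite{Su} proved it for a class of residues of foliations of complete intersection type. Sert\"oz \cite{Se} and Brasselet and Suwa \cite{BS} obtained further cases through the Nash modification. Corr\^ea and Suwa \cite{CSu} studied the behaviour of rationality under pull-back, and Corr\^ea and Seade \cite{CSe} proved the conjecture for certain classes of singular components; see also \cite{Bar}. The cases just listed restrict either the polynomial or the singularity. This paper addresses the following form of the question.

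\begin{ques}\label{q:2}
From which degree on is the residue rational for \emph{every} polynomial and \emph{every} singularity?
\end{ques}

We answer Question \ref{q:2} for the residue numbers of algebraic foliations, and in particular for those of all singular foliations on projective manifolds. The threshold is $2q+1$. In degree $l\geq 2q+1$ the residue takes rational values on all algebraic classes (Theorem \ref{thm:main}). In each degree $q+1\leq l\leq 2q$, elementary examples show that it need not.

No resolution of the singularities of $\cF$ is used. We show that the residue number $r$ satisfies $r^p=r$ modulo almost every prime $p$, which forces $r\in\Q$. The starting observation is that, for a vector field $v$ tangent to the leaves, the central differential operator $v^p-v^{[p]}$ has order at most \emph{one} in the directions transverse to the leaves. We deduce that $r^p-r$ is divisible by a product of $l-q-1$ extension classes, each of which uses up one conormal direction. This settles the degrees $l\geq 2q+2$. In the critical degree $2q+1$ one term survives. It vanishes because, in characteristic $p$, the normal bundle of a foliation is generically an extension of trivial foliated bundles.

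Several tools come from elsewhere. The use of $p$-curvature to prove rationality goes back to Katz's proof of the monodromy theorem \cite{Ka1}. We use the decomposition of the de Rham complex of Deligne and Illusie \cite{DI}, and the splitting module of Ogus and Vologodsky \cite{OV} in the form given in \cite{LSZ}. Our filtration $J$ is the one by the cohomology operators of a complete intersection \cite{Ei}. The fact that $p$-th powers give flat sections of the normal bundle is familiar in foliation theory, see \cite{CLLPT}.

The method has two limitations. It needs the foliation to be algebraic. Moreover, when $l<n$, it controls only the values of the residue on algebraic classes. We do not prove that the whole homology class is rational in general, and we prove nothing about non-algebraic foliations.

The paper is organized as follows. In \S\ref{sec:1}, we recall the residues and express them algebraically. In \S\ref{sec:2}, we state the main results, which are proved in \S\ref{sec:3}. The examples of \S\ref{sec:4} serve to show that the bounds are optimal. Appendices \ref{app:A} and \ref{app:B} contain the homological lemmas.

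\subsubsection*{Some conventions}
\begin{itemize}
\item The Chern class $c_i$ has degree $i$. An \emph{algebraic class} is a rational combination of cohomology classes of algebraic cycles.
\item Cohomology of a complex of sheaves means hypercohomology. We compute it with \v Cech cochains and the total differential $\mathbf D=\check\delta+(-1)^i\dd$.
\item Let $Y^\circ\subset Y$ be open, let $\cA_0$ be a complex on $Y$, and let $\cA\to\cA_0|_{Y^\circ}$ be a morphism. We write $H^\bullet(Y;\cA)$, with a semicolon, for the cohomology of the homotopy fibre product of $R\Gamma(Y,\cA_0)$ and $R\Gamma(Y^\circ,\cA)$ over $R\Gamma(Y^\circ,\cA_0)$. Products of complexes induce products on these groups.
\item We write $H^\bullet_\loc(\cA_0)$ for the cohomology with supports in $Y\setminus Y^\circ$. If $\cA$ is acyclic, then $H^\bullet(Y;\cA)=H^\bullet_\loc(\cA_0)$. If the morphism is zero, then $H^\bullet(Y;\cA)=H^\bullet_\loc(\cA_0)\oplus H^\bullet(Y^\circ,\cA)$.
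\end{itemize}

\section{Singular foliations and their residues}\label{sec:1}

\subsection{Residues}

\begin{definition}\label{def:fb}
A \emph{foliated bundle of codimension $q$} over a field consists of
\begin{enumerate}
\item a smooth, proper, geometrically connected variety $X$ of dimension $n$, and a dense Zariski open subset $U$;
\item an involutive subbundle $F_U\subset T_U$ of corank $q$;
\item a vector bundle $E$ on $X$, with a flat $F_U$-connection $\nabla$ on $E|_U$.
\end{enumerate}
It is \emph{normal} if $E|_U$ is the bundle $N_U=T_U/F_U$ with its Bott connection.
\end{definition}

All these data are algebraic. No condition is imposed on the poles of $\nabla$.

Suppose that the field is $\C$, and let $Z$ be a union of connected components of $X\setminus U$. A $C^\infty$ connection of type $(1,0)$ on $E$ is \emph{adapted} if it extends $\nabla$ outside a small neighbourhood of $X\setminus U$. Outside this neighbourhood, its curvature lies in the ideal generated by $N_U^*$. So does the difference of two adapted connections. The $(q+1)$-st power of this ideal is zero. Hence, for $\deg\varphi=l>q$, the Chern--Weil form of $\varphi$ is supported near $X\setminus U$. Its part near $Z$ defines a class $\Res_\varphi(E,Z)\in H_{2n-2l}(Z;\C)$, independent of the choices.

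For a singular foliation $\cF$, the residue $\Res_\varphi(\cF,Z)$ is defined in the same way from a finite locally free resolution $E_\bullet\to T_X/\cF$. One uses connections on the $E_i$ which, away from the singular set, are compatible with the differentials and with an adapted connection on $N_U$; see \cite{BB} or \cite[\S3]{KLW}. The next lemma is the Nash reduction of \cite{Se,BS}.

\begin{lemma}\label{lem:nash}
Let $\cF$ be an algebraic singular foliation of codimension $q$ on a smooth connected complex variety $X$. Let $Z$ be a compact connected component of its singular set. There are a normal foliated bundle $E$ of codimension $q$ and a proper birational map $f$ from its base to a smooth compactification of $X$, such that
\[
\Res_\varphi(\cF,Z)-f_*\Res_\varphi(E,f^{-1}Z)
\]
is rational for every rational $\varphi$ of degree $l>q$.
\end{lemma}

\begin{proof}
Let $U$ be the regular locus. Extend $T_X/\cF$ to a coherent sheaf on a smooth compactification, and choose a resolution $E_\bullet$. Choose $f$ with smooth source, an isomorphism over $U$, such that the pull-back of this sheaf modulo torsion is a vector bundle $E$. The complex $f^*E_\bullet\to E$ is exact on $U$. For connections as above, the form $\mathrm{ch}(f^*E_\bullet)-\mathrm{ch}(E)$ represents the Chern character of this complex in relative $K$-theory, which is rational. The form $\varphi(f^*E_\bullet)-\varphi(E)$ is a sum of products of its components with closed forms of rational class.
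\end{proof}

\subsection{An algebraic formula}\label{sec:alg}

Consider a foliated bundle over any field. Let $\pi\colon Y\to X$ be the bundle of complete flags in $E$, let $d$ be its relative dimension, and let $L_i$ be its tautological line bundles. Put
\[
Y^\circ=\pi^{-1}(U),\qquad m=n+d,\qquad \ell=l+d,\qquad h=l-q.
\]
The connection lifts $F_U$ to an involutive subbundle $F\simeq\pi^*F_U$ of $T_{Y^\circ}$, of corank $q+d$. It also gives each $L_i$ a flat $F$-connection. Let $N=T_{Y^\circ}/F$, and let $I\subset\Omega^\bullet_{Y^\circ}$ be the differential ideal generated by $N^*$. Then $I^{q+d+1}=0$.

Let $L$ be a line bundle on $Y$ with a flat $F$-connection on $Y^\circ$. Choose local frames $e_a$, and write $e_b=g_{ab}e_a$ and $\nabla e_a=\vartheta_ae_a$. The forms $\vartheta_a\in F^*$ are closed along $F$, and $\vartheta_b-\vartheta_a=\dlog g_{ab}|_F$. The pair $(\dlog g_{ab},\vartheta_a)$ defines classes
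\[
x(L)\in H^2(Y;I)\quad(\cA_0=\Omega_Y^\bullet),\qquad \bar x(L)\in H^1(Y;N^*)\quad(\cA_0=\Omega^1_Y).
\]
They lift the first Chern class in de Rham and in Hodge cohomology.

We regard $\varphi$ as a symmetric polynomial in the Chern roots, with integer coefficients. Let $\chi$ be a monomial of degree $d$ in these roots, with sign chosen so that its integral over the fibres of $\pi$ is $1$. We write $\chi\varphi(x)$ for the value of the product $\chi\varphi$ on the classes $x(L_i)$, and similarly for other classes. Since $\ell>q+d$, we have
\[
\chi\varphi(x)\in H^{2\ell}_\loc(\Omega^\bullet_Y),\qquad \chi\varphi(\bar x)\in H^{\ell}_\loc(\Omega^\ell_Y).
\]
Let $M_1,\dots,M_{n-l}$ be line bundles on $X$, and let $\gamma=c_1(M_1)\cdots c_1(M_{n-l})$. Let $\Tr_Z$ be the Grothendieck trace, applied to the summand of $H^m_\loc(\Omega^m_Y)$ supported on $\pi^{-1}Z$. The \emph{residue number} is
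\begin{equation}\label{eq:r}
r=\Tr_Z\big(\chi\varphi(\bar x)\cdot\pi^*\gamma\big).
\end{equation}
The classes $x(L)$ and $\bar x(L)$ come from a single class with $\cA_0=\Omega^{\geq1}_Y$. Consequently,
\begin{equation}\label{eq:hodge-dR}
\chi\varphi(x)\cdot\pi^*\gamma\in H^{2m}_\loc(\Omega_Y^\bullet)\quad\text{is the image of}\quad \chi\varphi(\bar x)\cdot\pi^*\gamma\in H^m_\loc(\Omega^m_Y).
\end{equation}

\begin{lemma}\label{lem:alg}
Over $\C$, we have $r=\pm\langle\Res_\varphi(E,Z),\gamma\rangle$.
\end{lemma}

\begin{proof}
Choose an adapted connection on $\pi^*E$ which preserves the flag, and let $\Theta_i$ be the Chern forms of the $L_i$. Away from $Y\setminus Y^\circ$, the $(1,1)$-part of $\Theta_i$ has coefficients in $N^*$. It is a Dolbeault representative of $\bar x(L_i)$, up to the usual factor $\pm2\pi i$. Represent $\gamma$ by a form of type $(n-l,n-l)$. Only the $(1,1)$-parts contribute to a form of top degree. So $r$ is, up to sign, the integral of $\chi\varphi(\Theta)\wedge\pi^*\gamma$ near $\pi^{-1}Z$.

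Now compare our connection with the pull-back of an adapted connection on $E$. Away from $Y\setminus Y^\circ$, the transgression form of $\varphi$ lies in the $l$-th power of the conormal ideal, and $\chi(\Theta)$ lies in its $d$-th power. Their product vanishes there. By Stokes' formula, we may replace $\varphi(\Theta)$ by the pull-back of the form which defines $\Res_\varphi(E,Z)$. Integration over the fibres completes the proof.
\end{proof}

\section{Main results}\label{sec:2}

The main statement of the paper is the following.

\begin{theorem}\label{thm:main}
Let $\cF$ be an algebraic singular foliation of codimension $q\geq1$ on a smooth complex variety $X$ of dimension $n$. Let $Z$ be a compact connected component of its singular set. Let $\varphi$ be a rational polynomial in the Chern classes, homogeneous of degree $l$, with
\[
2q+1\leq l\leq n .
\]
Then $\langle\Res_\varphi(\cF,Z),\gamma\rangle\in\Q$ for every algebraic class $\gamma\in H^{2n-2l}(X;\Q)$.
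\end{theorem}

Thus $\Res_\varphi(\cF,Z)$ is a rational class whenever $H^{2n-2l}(Z;\Q)$ is spanned by restrictions of algebraic classes. This is always the case for $l=n$. Together with \S\ref{sec:4}, this gives a complete answer in top degree.

\begin{corollary}\label{cor:top}
Let $k,q\geq1$. The following statements are equivalent:
\begin{enumerate}
\item[(i)] for every singular foliation of dimension $k$ and codimension $q$ on a projective manifold, and every rational $\varphi$ of degree $k+q$, all the residues $\Res_\varphi(\cF,Z)$ are rational numbers;
\item[(ii)] $k>q$.
\end{enumerate}
\end{corollary}

For bundles other than the normal bundle, the threshold is one higher.

\begin{theorem}\label{thm:bundle}
Let $E$ be a foliated bundle of codimension $q\geq0$ over $\C$, and let $\varphi$ be rational of degree $l$, with $2q+2\leq l\leq n$. Then $\langle\Res_\varphi(E,Z),\gamma\rangle\in\Q$ for every algebraic class $\gamma\in H^{2n-2l}(X;\Q)$. For every $q$, this can fail in degree $2q+1$.
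\end{theorem}

\begin{remark}
If $\varphi=\varphi_1\varphi_2$ with both factors rational and of degree $>q$, then rationality has a topological explanation. Near $Z$, the class $\varphi_1$ has a rational lift $\xi$ with support in $Z$. As both factors are localized on $Z$, the residue is dual to $\xi\cup\varphi_2$. This argument does not reach polynomials such as $c_1^{2q+1}$ or $c_q^3$.
\end{remark}

The rationality assertions will follow from a congruence.

\begin{theorem}\label{thm:modp}
Consider a foliated bundle of codimension $q$ over a finite field $\FF$. Assume that the characteristic $p$ is large in terms of $n$ and the rank of $E$, and that $X$, $E$ and the $M_j$ lift to the Witt vectors $\mathbb W_2(\FF)$. Suppose that either
\begin{enumerate}
\item[(a)] $l\geq 2q+2$, or
\item[(b)] $l=2q+1\geq3$ and the foliated bundle is normal.
\end{enumerate}
Then the residue number \eqref{eq:r} satisfies $r^p=r$.
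\end{theorem}

\section{Proof of the main results}\label{sec:3}

Until \S\ref{sec:concl}, we work in the setting of Theorem \ref{thm:modp}. In particular $p>2m+2$ and $h\geq2$.

A prime denotes the Frobenius twist. So $T'$ and $\Omega'$ are the tangent and cotangent bundles of $Y'$, and $F'\subset T'$ is the twist of $F$. We identify the spaces underlying $Y$ and $Y'$. We put $R=\cO_{Y'}$, $\cO=\cO_Y$ and $V=(F')^*$. Unmarked tensor products are over $R$.

Let $D$ be the enveloping algebra of the Lie algebroid $T=T_Y$. For a vector field $v$, we write $v^p$ for its $p$-th power in $D$, and $v^{[p]}$ for its $p$-th iterate as a derivation. We use the following classical facts \cite{Ka1,Ka2,OV}.
\begin{itemize}
\item The formula $z(v')=v^p-v^{[p]}$ defines an $R$-linear map from $T'$ to the centre of $D$. Its image kills $\cO$. Thus $D$ is an algebra over $S=\Sym_RT'$.
\item The Cartier operator $C$ identifies $\mathcal H^i(\Omega_Y^\bullet)$ with $\ext^i\Omega'$, and $C(\dlog g)=\dlog g'$.
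\item For a function $f$ and a closed $1$-form $\omega$,
\begin{equation}\label{eq:cartier}
(v+f)^p=v^p+v^{p-1}(f)+f^p,\qquad (C\omega)(v')=\omega(v^{[p]})-v^{p-1}(\omega(v)).
\end{equation}
\end{itemize}
For a module $M$ over a dg algebra $B$, we denote by $\sC(B,M)$ the dg algebra of Appendix \ref{app:A}. It computes $R\Hom_B(M,M)$. By Lemma \ref{lem:A}, we have $\sC(D,\cO)\simeq\Omega^\bullet_Y$.

\subsection{Two filtered algebras}

\textbf{Step 1: killing the $p$-curvature along the leaves.}
For an $S$-algebra $B$, we define two dg algebras on $Y^\circ$:
\[
B^\flat=B\otimes\ext(F'[1]),\qquad B^\sharp=B\otimes\Sym F'\otimes\ext(F'[1]).
\]
Write $\eta_s$ for the generator of degree $-1$ attached to $s\in F'$. In $B^\flat$, its differential is the image of $s\in S$ in $B$. In $B^\sharp$, its differential is $s\in\Sym F'$. There are natural homomorphisms
\begin{equation}\label{eq:maps}
B\longrightarrow B^\sharp\longrightarrow B^\flat ,
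\end{equation}
where the second one sends $s\in\Sym F'$ to the image of $s$ in $B$. A $B$-module killed by $T'$ is a module over all three algebras. The number of factors $\eta$ defines a decreasing filtration $J^\bullet$ on cochains. We put
\[
\cC=\sC(D^\flat,\cO),\qquad\text{so that}\qquad \cC/J^1\cC=\sC(D,\cO).
\]

\textbf{Step 2: the transverse order.}
Filter $D$ by giving order $0$ to $\cO$ and $F$, and order $1$ to $T$. The part of order $0$ is the enveloping algebra $D_F$ of $F$. By Lemma \ref{lem:A}, the induced filtration on $\sC(D,\cO)$ corresponds to the powers of the ideal $I$.

If $v\in F$, then $v^p\in D_F$ and $v^{[p]}\in T$. So \emph{$z(v')$ has order at most $1$}. Giving order $1$ to the $\eta_s$ therefore defines a filtration of the dg algebra $D^\flat$. Let $I^\bullet\cC$ be the induced multiplicative filtration. We have $\cC/I^1\cC=\sC(D_F,\cO)$. We write $J^jI^a$ for $J^j\cap I^a$.

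\begin{lemma}\label{lem:key}
The inclusion $J^hI^\ell\cC\subset I^\ell\cC$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
The graded algebra of $D^\flat$ for the number of factors $\eta$ is the enveloping algebra of $T\oplus(\cO\otimes F')[1]$, with zero differential. Lemma \ref{lem:A} gives
\[
\gr^j_JI^\ell\cC\simeq I^{\ell-j}\otimes\Sym^jV\,[-2j].
\]
For $j<h$ we have $\ell-j>q+d$, so the right-hand side is zero.
\end{proof}

\textbf{Step 3: a commutative model.}
The algebra $D^\sharp$ is the enveloping algebra of the dg Lie algebroid
\[
\mathfrak L=T\oplus(\cO\otimes F')\oplus(\cO\otimes F')[1],
\]
in which both copies of $F'$ are central. Its Chevalley--Eilenberg algebra is
\[
\cW=\Omega^\bullet_{Y^\circ}\otimes W,\qquad W=\ext(V[-1])\otimes\Sym(V[-2]).
\]
For $\sigma\in V$, we write $\sigma(\theta)$ and $\sigma(t)$ for the generators of degrees $1$ and $2$, so that $\dd\sigma(\theta)=\sigma(t)$. The filtration $J$ is the $t$-adic one. We give \emph{$W$-weight} $1$ to both generators, and denote by $W_w$ the part of $W$-weight $w$. For $0<w<p$, the complex $W_w$ is contractible: a contraction is $1/w$ times the derivation $\sigma(t)\mapsto\sigma(\theta)$.

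The formulas of Jacobson and Hochschild for $(u+v)^{[p]}$ and $(fv)^{[p]}$ show that $v\mapsto v^{[p]}$ is $p$-linear modulo $F$ on sections of $F$. Hence the sections
\[
v\quad\text{and}\quad v^{[p]}+v'\qquad(v\in F)
\]
span a subbundle $A\subset T\oplus(\cO\otimes F')$ of corank $q+d$. It is involutive, because $\mathrm{ad}(v^{[p]})=\mathrm{ad}(v)^p$. By the same formulas, a bundle with a flat $F$-connection becomes an $A$-module, on which $v^{[p]}+v'$ acts by $\nabla_v^p$.

Give order $0$ to $A$ and order $1$ to $\mathfrak L$. The induced filtration $I^\bullet\cW$ is by the powers of the ideal $\ker(\cW\to\ext A^*)$. This ideal is locally generated by the $\sigma(t)$ and by $q+d$ elements of degree $1$. Therefore
\begin{equation}\label{eq:IJ}
I^a\cW\subset J^{a-q-d}\cW .
\end{equation}
The map $D^\sharp\to D^\flat$ sends $v^{[p]}+v'$ to $v^p\in D_F$, so it respects the order. We obtain a morphism of dg algebras
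\[
\cC\longrightarrow\sC(D^\sharp,\cO)\simeq\cW
\]
which respects both filtrations $I$ and $J$.

\subsection{Lifting the Chern classes}

Let $L$, $g_{ab}$ and $\vartheta_a$ be as in \S\ref{sec:alg}. Let $\vartheta^A_a\in A^*$ be the connection forms of the $A$-module $L$. They extend the $\vartheta_a$, and \eqref{eq:cartier} gives
\begin{equation}\label{eq:thetaA}
\vartheta^A_a(v^{[p]}+v')=v^{p-1}(\vartheta_a(v))+\vartheta_a(v)^p .
\end{equation}
The pair $(\dlog g_{ab},\vartheta^A_a)$ defines a class $x^A(L)\in H^2(Y^\circ,I^1\cW)$.

\begin{proposition}\label{prop:lift}
There is a class $\tilde x(L)\in H^2(Y;I^1\cC)$, with $\cA_0=\sC(D,\cO)$, whose images in $H^2(Y;I)$ and $H^2(Y^\circ,I^1\cW)$ are $x(L)$ and $x^A(L)$.
\end{proposition}

\begin{proof}
A closed $1$-form $\omega$ defines a derivation $\delta_\omega\colon D\to\End_R\cO$ which vanishes on $\cO$ and sends $v$ to $\omega(v)$. It is a cocycle of degree $1$ in $\sC(D,\cO)$. Likewise, $\vartheta_a$ defines a derivation $\delta_{\vartheta_a}$ of $D_F$. By \eqref{eq:cartier},
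\[
\delta_\omega(v^p)=v^{p-1}(\omega(v)),\qquad \delta_\omega(z(v'))=-(C\omega)(v').
\]
We extend $\delta_\omega$ by zero to $D^\flat$. For $\sigma\in V$, let $\iota_\sigma\in\cC$ be the cocycle of degree $2$ given by the $D$-linear derivation $\eta_s\mapsto\pm\sigma(s)$. We fix the sign so that its image in $\cW$ is $\sigma(t)$. With $\sigma=C\omega|_{F'}$, the image of $\delta_\omega$ in $\cW$ is $\omega-\sigma(\theta)$, and $\dd\delta_\omega=-\iota_\sigma$.

Let $\vartheta'_a\in V$ be the twist of $\vartheta_a$. Since $C(\dlog g_{ab})|_{F'}=\vartheta_b'-\vartheta_a'$, the cochain
\[
c=\big(\delta_{\dlog g_{ab}},\,-\iota_{\vartheta'_a}\big)
\]
is a cocycle in $\cC$. Its image in $\sC(D,\cO)$ is defined on all of $Y$. Its image in $\cC/I^1\cC=\sC(D_F,\cO)$ is $\mathbf D(\delta_{\vartheta_a})$. These data define $\tilde x(L)$, and its image in $H^2(Y;I)$ is $x(L)$.

In $\cW$, the cocycle $c$ becomes $(\dlog g_{ab})-\mathbf D(\vartheta_a'(\theta))$. The primitive $\delta_{\vartheta_a}$ becomes the form on $A$ which extends $\vartheta_a$ and takes the value $v^{p-1}(\vartheta_a(v))$ on $v^{[p]}+v'$. Add $\mathbf D(\vartheta'_a(\theta))$ to the cocycle and $\vartheta_a'(\theta)|_A$ to the primitive. By \eqref{eq:thetaA}, the result is $(\dlog g_{ab},\vartheta_a^A)$.
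\end{proof}

\subsection{The Cartier transform}

Write $\ext\Omega'$ for $\ext(\Omega'[-1])$ with zero differential. On $Y^\circ$, consider the Koszul algebra
\[
K=\ext\Omega'\otimes\Sym(V[-2]),\qquad \dd\omega=\omega|_{F'}(t),
\]
with its $t$-adic filtration $J$. We give \emph{weight} $1$ to $\Omega'$, $\theta$ and $t$. The part $K_w$ of weight $w$ is a resolution of $\ext^wN'^*[-w]$. There is a morphism $K\to\ext\Omega'\otimes W$, given by $\omega\mapsto\omega+\omega|_{F'}(\theta)$ and $t\mapsto t$.

\begin{proposition}\label{prop:cartier}
After restricting the upper row to weights $<p$, there is a commutative diagram
\[
\begin{CD}
K@>>>\ext\Omega'\otimes W@>>>\ext\Omega'\\
@V{\Psi}VV @V{\Psi}VV @V{\Psi}VV\\
\cC@>>>\cW@>>>\Omega_Y^\bullet
\end{CD}
\]
whose right column is defined on all of $Y$. The maps $\Psi$ are given by compatible zigzags of $J$-filtered dg algebras. They respect products of total weight $<p$, and satisfy the following.
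\begin{enumerate}
\item The right arrow is a quasi-isomorphism and induces $C^{-1}$. If a line bundle $M$ lifts to $\mathbb W_2(\FF)$, then $\Psi(c_1(M'))=c_1(M)$.
\item The middle arrow preserves the $W$-weight. In each $W$-weight $\leq m$, it is a quasi-isomorphism on every $J^j$.
\item The left arrow induces isomorphisms $H^i(Y;J^jK)\simeq H^i(Y;J^j\cC)$ for $i\leq2m$ and all $j$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: the splitting module} \cite{OV,LSZ}. The variety $Y$ lifts to $\mathbb W_2(\FF)$. Choose local lifts $\phi_a$ of Frobenius. As in \cite{DI}, put
\[
\zeta_a=\dd\phi_a/p\in\Omega^1_Y\otimes T',\qquad h_{ab}=(\phi_b^*-\phi_a^*)/p\in\cO\otimes T'.
\]
Then $\zeta_a$ is closed, $C\zeta_a=\mathrm{id}$, $\dd h_{ab}=\zeta_b-\zeta_a$, and $(h_{ab})$ is a cocycle. Let $\bar S=S/(T')^p$. Glue the local modules $\cO\otimes\bar S$, with the flat connections $\dd-\zeta_a$, by the truncated exponentials $\exp(h_{ab})$. We obtain a $D$-module $\mathcal B$, locally free over $\bar S$, with $\mathcal B/T'\mathcal B=\cO$. By \eqref{eq:cartier}, the element $z(s)$ acts on $\mathcal B$ by $s$. So $D\to\End_{\bar S}\mathcal B$ is a morphism of $S$-algebras.

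\textbf{Step 2: the zigzag.} Let $\mathcal E$ be the $\bar S$-linear category with the two objects $\bar S$ and $\mathcal B$. It acts on the reductions of these objects modulo $T'$. Restriction gives morphisms of dg algebras
\[
\sC(\bar S,R)\xleftarrow{\ \sim\ }\sC(\mathcal E)\longrightarrow\sC(\End_{\bar S}\mathcal B,\cO)\longrightarrow\sC(D,\cO).
\]
The first is a quasi-isomorphism by Morita invariance. The same zigzag exists after applying $\flat$ or $\sharp$, and \eqref{eq:maps} makes the three zigzags compatible. In weights $<p$, the cochains of $\bar S$, $\bar S^\sharp$ and $\bar S^\flat$ are those of $S$, $S^\sharp$ and $S^\flat$. The latter are enveloping algebras of abelian dg Lie algebras. Lemma \ref{lem:A} therefore identifies these cochains with the upper row of the diagram.

\textbf{Step 3: the three properties.} In weight $1$,  the right arrow is the class of the extension
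\[
0\to\cO\otimes T'\to\mathcal B/(T')^2\mathcal B\to\cO\to0 .
\]
Up to sign, it is therefore the Deligne--Illusie map given by $(\zeta_a,h_{ab})$. If the sign is negative, we compose $\Psi$ with $(-1)^{\mathrm{weight}}$. By multiplicativity, $\Psi$ induces $C^{-1}$ in all degrees.

Let $\tilde g_{ab}$ be the transition functions of a lift of $M$, and write $\phi_a^*\tilde g'_{ab}=\tilde g_{ab}^{\,p}(1+pu_{ab})$. Taking logarithmic derivatives, and using the cocycle relation, we find
\[
\zeta_a(\dlog g'_{ab})-\dlog g_{ab}=\dd u_{ab},\qquad h_{ab}(\dlog g'_{bc})=u_{ab}+u_{bc}-u_{ac}.
\]
So $\Psi(c_1(M'))-c_1(M)$ is the coboundary of $\pm u$. This proves item 1.

By the K\"unneth formula, the middle arrow is the tensor product of the right one with $W$. This proves item 2. For the same reason, the left arrow on $\gr^j_J$ is the tensor product of the right one with $\Sym^jV[-2j]$, for $j\leq m+1$. On both sides, the cohomology sheaves of $J^{m+2}$ lie in degrees $\geq 2m+4$. This proves item 3.
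\end{proof}

We now put
\[
\Phi=\chi\varphi(\tilde x)\in H^{2\ell}(Y;I^\ell\cC).
\]
Since $\ext^\ell N'^*=0$, we have $H^{2\ell}(Y;K_\ell)=H^\ell_\loc(\ext^\ell\Omega')$. This group contains the twist $\chi\varphi(\bar x')$ of $\chi\varphi(\bar x)$.

\begin{lemma}\label{lem:twist}
The image of $\Phi$ in $H^{2\ell}(Y;\cC)$ is $\Psi(\chi\varphi(\bar x'))$.
\end{lemma}

\begin{proof}
Through $\Psi$, the image of $\tilde x(L_i)$ is an element of
\[
H^2(Y;K)=H^2(Y',R)\oplus H^1(Y';N'^*)\oplus H^0(Y';\ext^2N'^*).
\]
The first and third summands inject into $H^2(Y',\ext\Omega')$. As $L_i$ lifts, item 1 of Proposition \ref{prop:cartier} shows that our element is a class $y_i\in H^1(Y';N'^*)$ lifting $c_1(L_i')$.

The class $\bar x(L_i)'$ is another such lift. Now $\ell-1>q+d$, so a product of $\ell-1$ classes of $H^1(Y';N'^*)$ lies in $H^{\ell-1}_\loc(\ext^{\ell-1}\Omega')$. Its product with one more class depends only on the image of that class in $H^1(Y',\Omega')$. We may thus replace the $y_i$ by the $\bar x(L_i)'$, one factor at a time.
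\end{proof}

\subsection{The critical degree}

In this subsection we are in case (b), so that $E|_U=N_U$ and $h=q+1$. Let $\KK$ be the function field of $U$.

\begin{lemma}\label{lem:flag}
Over $\KK$, the normal bundle has a complete flag, invariant under the Bott connection, whose graded pieces have non-zero flat sections.
\end{lemma}

\begin{proof}
Choose functions whose differentials restrict to a basis of $F_\KK^*$. The dual basis $v_1,\dots,v_k$ of $F_\KK$ consists of commuting derivations. All the iterates $v_i^{[p^j]}$, $j\geq0$, commute with one another. Hence their span $\bar F$ is closed under brackets and $p$-th powers, and they give flat sections which span $\bar F/F_\KK$.

By Jacobson's correspondence \cite{Ja}, $\bar F$ consists of all the derivations which vanish on the field $\KK_0$ of first integrals. So the dual of $T_\KK/\bar F$ is spanned by the flat sections $\dd f$ with $f\in\KK_0$. Thus both $\bar F/F_\KK$ and $T_\KK/\bar F$ have flat bases.
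\end{proof}

By \eqref{eq:IJ}, the image $\chi\varphi(x^A)$ of $\Phi$ defines a class in $H^{2\ell}(Y^\circ,J^h\cW)$.

\begin{proposition}\label{prop:critical}
The component of $W$-weight $l$ of this class is zero.
\end{proposition}

\begin{proof}
\textbf{Step 1: descent to $U$.} Define $A_U$ and the filtered algebra $\cW_U$ from $(U,F_U)$ in the same way as $A$ and $\cW$. Then $I^l\cW_U\subset J^h\cW_U$, and $\pi^*\colon\cW_U\to\cW$ respects the filtrations.

Locally, extend the $A_U$-module structure of $N_U$ to connections with coefficients in $\cW_U^1$. Their curvatures and their differences lie in $I^1\cW_U$. The simplicial Chern--Weil construction \cite{Bo2,Du} gives a class
\[
\Phi_U=\varphi(N_U)\in H^{2l}(U,I^l\cW_U).
\]
This construction, its multiplicativity and its independence of the connections are given by universal formulas whose denominators are bounded in terms of $l$. They are therefore valid for large $p$. On $Y^\circ$ we may use connections which preserve the flag, so $\pi^*\Phi_U=\varphi(x^A)$.

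The image of $\chi(x^A)$ in $H^\bullet(Y^\circ,\cW)$ has $W$-weight $0$, because $W_w$ is contractible for $0<w\leq d$. Moreover $J^h\cW$ is an ideal. So it suffices to prove that the component of $W$-weight $l$ of $\Phi_U$ vanishes in $H^{2l}(U,J^h\cW_U)$.

\textbf{Step 2: restriction to an invariant flag.} The flag of Lemma \ref{lem:flag} is a rational section of $\pi$. Let $\Sigma\subset Y^\circ$ be the closure of its image. Let $\bar\Omega^\bullet$ be the image of $\Omega^\bullet_{Y^\circ}$ in the constant sheaf $\Omega^\bullet_\KK$ on $\Sigma$, and put
\[
\bar\cW=\bar\Omega^\bullet\otimes W\ \subset\ \cW_\KK=\Omega^\bullet_\KK\otimes W .
\]
Here $\cW_\KK$ is the generic stalk of $\cW_U$. The section is tangent to $F$, hence also to the iterates $v^{[p]}$. So the restriction $\cW\to\cW_\KK$ respects $I$. In particular, it maps $I^l\cW$ into $J^h\bar\cW$.

We apply Lemma \ref{lem:birational} to the complex $J^hW_l$. It is then enough to show that each monomial $x^A(L_{i_1})\cdots x^A(L_{i_l})$ has zero component of $W$-weight $l$ in $H^{2l}(\Sigma,J^h\bar\cW)$.

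\textbf{Step 3: a primitive without poles.} Let $L$ be one of the $L_i$. Extend its forms $\vartheta^A_a$ to local sections $\Theta_a$ of $\cW^1$. Then $x^A(L)$ is represented by the cocycle
\[
c=(\dlog g_{ab})-\mathbf D(\Theta_a),
\]
which has values in $I^1\cW$ and has $W$-weights $0$ and $1$.

Over $\KK$, the bundle $L$ has a non-zero flat section $f_ae_a$. This section is also killed by the operators $\nabla_v^p$. Hence, after restriction to $\Sigma$,
\[
c=\mathbf Db,\qquad\text{where}\qquad b_a=-\Theta_a-\dlog f_a\in I^1\cW_\KK .
\]
The cochain $b$ has poles, \emph{but only in $W$-weight $0$}.

Write $b_i$ and $c_i$ for these cochains when $L=L_i$. Then
\[
c_{i_1}c_{i_2}\cdots c_{i_l}=\mathbf D(b_{i_1}c_{i_2}\cdots c_{i_l}),
\]
and the primitive has values in $I^l\cW_\KK\subset J^h\cW_\KK$. Its component of $W$-weight $l$ is the product of the components of $W$-weight $1$ of its $l$ factors. None of these has poles. So this component has values in $J^h\cW_\KK\cap\bar\cW=J^h\bar\cW$. Since $\mathbf D$ preserves the $W$-weight, the proposition follows.
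\end{proof}

\subsection{Conclusion}\label{sec:concl}

\begin{proof}[Proof of Theorem \ref{thm:modp}]
By Lemma \ref{lem:key}, the class $\Phi$ lifts to $H^{2\ell}(Y;J^hI^\ell\cC)$. By Proposition \ref{prop:cartier}, its image in $H^{2\ell}(Y;J^h\cC)$ is $\Psi(\alpha,\beta)$ for some
\[
(\alpha,\beta)\in H^{2\ell}(Y;J^hK)=H^{2\ell}_\loc(\ext\Omega')\oplus H^{2\ell}(Y^\circ,J^hK).
\]
Proposition \ref{prop:lift} gives $\Psi(\alpha)=\chi\varphi(x)$. Let $\alpha_\ell$ and $\beta_\ell$ be the components of weight $\ell$. As $K_\ell$ is acyclic, there is a morphism
\[
\kappa\colon J^hK_\ell\longrightarrow J^1K_\ell\simeq\ext^\ell\Omega'[-\ell-1].
\]
Let $\partial\colon H^{\ell-1}(Y^\circ,\ext^\ell\Omega')\to H^\ell_\loc(\ext^\ell\Omega')$ be the boundary map. Lemma \ref{lem:twist} now reads
\begin{equation}\label{eq:defect}
\chi\varphi(\bar x')=\alpha_\ell\pm\partial\kappa(\beta_\ell).
\end{equation}

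We multiply \eqref{eq:defect} by $\pi^*\gamma'$ and apply $\Tr_Z$. The left-hand side gives the Frobenius twist of $r$, namely $r^p$.

The term $\alpha_\ell$ gives $r$. Indeed, $\Psi(\pi^*\gamma')=\pi^*\gamma$, so that
\[
\alpha_\ell\cdot\pi^*\gamma'=C\big(\chi\varphi(x)\cdot\pi^*\gamma\big)\quad\text{in }H^m_\loc(\ext^m\Omega').
\]
We then use \eqref{eq:hodge-dR} and the equality $\Tr\circ\, C=\Tr$. The latter holds because $H^m(Y,\Omega^m_Y)$ is spanned by the class of a point, which is a product of logarithmic forms and so is preserved by $C$.

It remains to see that the last term gives zero. Let $\Omega_0=\pi^*\Omega^1_{X'}\subset\Omega'$ and $\Delta=\det(\Omega'/\Omega_0)$. Since $\pi^*\gamma'$ has coefficients in $\ext^{n-l}\Omega_0$, only the image of $\kappa(\beta_\ell)$ under the projection $\ext^\ell\Omega'\to\Delta\otimes\ext^l\Omega_0$ matters.

On $Y^\circ$, the map $\Omega_0\to V$ is onto and its kernel has rank $q$. Let $K^0_l$ be the part of weight $l$ of its Koszul algebra. The projections $\ext^{a+d}\Omega'\to\Delta\otimes\ext^a\Omega_0$ form a $J$-filtered chain map $K_\ell\to\Delta\otimes K^0_l[-d]$. The image we need is therefore obtained by applying the morphism $\kappa^0$ of Lemma \ref{lem:koszul} to the image of $\beta_\ell$.

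In case (a), we have $\kappa^0=0$. In case (b), the result depends only on the image of $\beta_\ell$ in the cohomology of $\Delta\otimes J^hW_l[-d]$. The map to this complex is, up to sign, the composition
\[
J^hK_\ell\longrightarrow\ext^d\Omega'\otimes J^hW_l[-d]\longrightarrow\Delta\otimes J^hW_l[-d],
\]
where the first arrow is the component of $W$-weight $l$ of $K\to\ext\Omega'\otimes W$. That arrow kills $\beta_\ell$, by Proposition \ref{prop:critical} and item 2 of Proposition \ref{prop:cartier}. In both cases, $r^p=r$.
\end{proof}

\begin{proof}[Proof of the rationality assertions of Theorems \ref{thm:main} and \ref{thm:bundle}]
Algebraic classes extend to a smooth compactification. By Lemma \ref{lem:nash}, we may thus start from a foliated bundle over $\C$ which satisfies (a) or (b).

An algebraic class is a rational combination of components of Chern characters of vector bundles. Pull the foliated bundle back to the product of their flag bundles, using the inverse image foliation. This preserves $q$, $l$ and normality. By the projection formula, we may assume that $\gamma$ is a product of first Chern classes of line bundles. We may also assume that $\varphi$ has integer coefficients. By Lemma \ref{lem:alg}, we have to prove that the number $r$ of \eqref{eq:r} is rational.

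All the data are defined over a finitely generated subring $\Lambda\subset\C$. After localizing $\Lambda$, we may assume that:
\begin{itemize}
\item $\Lambda$ is smooth over $\Z$, and its residue characteristics are large;
\item every fibre is a foliated bundle satisfying (a) or (b);
\item the models of $Z$ and of the rest of $X\setminus U$ are disjoint.
\end{itemize}
Formula \eqref{eq:r} makes sense over $\Lambda$, and it commutes with base change because the trace does \cite{Co}. So $r\in\Lambda$, and its value at a closed point is the residue number of the fibre. By smoothness, each homomorphism from $\Lambda$ to a finite field $\FF$ lifts to $\mathbb W_2(\FF)$. Theorem \ref{thm:modp} shows that $r$ takes its values in the prime field at all closed points of $\mathrm{Spec}\,\Lambda$.

By Chevalley's theorem, every closed point of some dense open subset of $\mathrm{Spec}\,\Z[r]$ then has a prime residue field. This is impossible if $r$ is transcendental. So $\Q(r)$ is a number field in which almost all primes split completely. By Chebotarev's theorem, $\Q(r)=\Q$.
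\end{proof}

\section{Examples}\label{sec:4}

These examples prove the remaining assertions of Corollary \ref{cor:top} and Theorem \ref{thm:bundle}.

Let $B=(\C/\Z[i])^g$. A symmetric integer matrix $P$ of size $g$ defines a line bundle $L_P$ on $B$. Its factor of automorphy at a lattice point $\lambda$ is a constant times $\exp(\pi z^tP\bar\lambda)$. Let $Q$ be a second such matrix, and put $x=c_1(L_P)$ and $y=c_1(L_Q)$. Then $\int_Be^{ax+by}=\det(aP+bQ)$. Expanding in monomials, we get, for $\rho\neq0$,
\begin{equation}\label{eq:integral}
\int_B\frac{(\rho+x)^{g+1}}{1+y}=\det(P\partial_a+Q\partial_b)\,\frac{a^{g+1}}{b}\Big|_{(\rho,1)}=(g+1)!\int_0^\rho\det(P-tQ)\,\dd t .
\end{equation}

On the total space of $L_P\oplus L_Q$, with fibre coordinates $u_1,u_2$, consider the vector field $v=\rho u_1\partial_{u_1}+u_2\partial_{u_2}$. If $Pw=\rho Qw$, the lattice point $\lambda$ transforms the constant field $\partial_w$ into $\partial_w+\pi(w^tQ\bar\lambda)v$. Hence $v$ and these fields $\partial_w$ generate a singular foliation $\cF$, whose singular set is the zero section $Z$. It is defined by a subbundle of the Atiyah algebroid on $B$, so it is algebraic and extends to $\mathbb P(L_P\oplus L_Q\oplus\cO)$.

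We take $\rho=\sqrt2$. For $(P,Q)$ we take the direct sum of $j$ copies of the pair
\[
\begin{pmatrix}1&1\\1&-1\end{pmatrix},\quad\begin{pmatrix}1&0\\0&1\end{pmatrix}
\]
and of $e$ copies of the pair of scalars $(1,0)$. Thus $g=2j+e$, and $\ker(P-\rho Q)$ has dimension $j$.

\begin{enumerate}
\item \emph{The normal sheaf.} Let $1\leq k\leq q$, and take $j=k-1$ and $e=q-k$. Then $\cF$ has dimension $k$ and codimension $q$, and $n=g+2$. A connection adapted to $\cF$ on the determinant of the normal sheaf is also adapted to the action of $v$. Bott's residue formula \cite{Bo1} therefore gives
\[
\Res_{c_1^n}(\cF,Z)=\int_B\frac{(\rho+x+1+y)^n}{(\rho+x)(1+y)} .
\]
The function $(a+b)^n/ab$ is the sum of $a^{g+1}/b$, $b^{g+1}/a$ and a homogeneous polynomial of degree $g$ with integer coefficients. By \eqref{eq:integral}, the residue is congruent modulo $\Z$ to
\[
(g+1)!\left(\int_0^{\sqrt2}(t^2-2)^j\,\dd t+\int_0^{1/\sqrt2}(1-2t^2)^j(-t)^e\,\dd t\right).
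\]
Let $c=\int_0^1(1-s^2)^j\,\dd s$, a positive rational number. The first integral is $(-2)^jc\sqrt2$. The second is rational if $e$ is odd. If $e$ is even, it is $c'\sqrt2$ with $c'$ rational and $0<c'\leq c/2$. So the residue is irrational. For $k=q=2$, it equals $-8-6\sqrt2$.

Now multiply by a projective space contained in the leaves, and pair with the class of a point of that factor. This shows that the conclusion of Theorem \ref{thm:main} fails for all $q+1\leq l\leq 2q$ and $n\geq l$.

\item \emph{A foliated line bundle.} Take $j=q$ and $e=0$. The foliation $\cF$ projects to a foliation of codimension $q$ on the total space of $L_Q$, which has dimension $2q+1$. Away from the zero section, it defines a flat partial connection on the pull-back $E$ of $L_P$, for which $u_2\partial_{u_2}$ acts with weight $\rho$. By Bott's formula and \eqref{eq:integral}, the residue along the zero section is
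\[
\Res_{c_1^{2q+1}}(E,B)=(2q+1)!\int_0^{\sqrt2}(t^2-2)^q\,\dd t\notin\Q .
\]
\end{enumerate}

\appendix

\section{Cochains of enveloping algebras}\label{app:A}

Let $B$ be a sheaf of dg $R$-algebras in degrees $\leq0$, whose terms are projective over $R$ on affine open sets. Let $M$ be a $B$-module which is a vector bundle over $R$, placed in degree $0$. We put
\[
\sC(B,M)=\prod_{i\geq0}\Hom_R\big(B[1]^{\otimes i},\End_RM\big),
\]
with the Hochschild differential and the cup product. By the bar resolution, this dg algebra computes $R\Hom_B(M,M)$. It is contravariant in $B$.

The same definition applies to a module over a dg category with finitely many objects. Restriction to one object is a quasi-isomorphism if, locally, the other objects are finite direct sums of copies of it. This is the Morita invariance used in \S\ref{sec:3}.

An increasing multiplicative filtration on $B$ gives a decreasing multiplicative filtration on $\sC(B,M)$. Its $a$-th step consists of the cochains which vanish on tensors of total order $<a$. On affine open sets, all the terms are products of vector bundles. So quasi-isomorphisms can be checked on these sets, and affine covers compute the cohomology.

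\begin{lemma}\label{lem:A}
Let $\mathfrak L$ be an $R$-linear dg Lie algebroid over $\cO$, or over $R$, which is locally free and concentrated in degrees $-1$ and $0$. There is a natural zigzag of quasi-isomorphisms of dg algebras between $\sC(U\mathfrak L,\cO)$, respectively $\sC(U\mathfrak L,R)$, and the Chevalley--Eilenberg algebra of $\mathfrak L$. It respects gradings of $\mathfrak L$, and it is a filtered quasi-isomorphism for filtrations of $\mathfrak L$ by subbundles.
\end{lemma}

\begin{proof}
We treat the case of $\cO$, the other being identical. Inside $\sC(U\mathfrak L,\cO)$, consider the cochains which are $\cO$-bilinear, factor through the tensor product over $\cO$, and vanish when an argument lies in $\cO$. They form a dg subalgebra. It is the complex attached to the normalized bar resolution of $\cO$ relative to $\cO$.

Restrict these cochains to $\mathfrak L$ and antisymmetrize. This is a morphism of dg algebras to the Chevalley--Eilenberg algebra. It is dual to the inclusion of the Koszul resolution in the normalized bar resolution. By the Poincar\'e--Birkhoff--Witt theorem \cite{Ri}, all three resolutions are projective resolutions of $\cO$. So both maps are quasi-isomorphisms. The same argument applies to the associated graded algebroid, which gives the filtered statement.
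\end{proof}

\section{Two lemmas}\label{app:B}

Let $0\to N_0\to\Omega_0\to V\to0$ be an exact sequence of vector bundles in characteristic $p>l$, where $N_0$ has rank $q$ and $h=l-q\geq1$. Let $K^0_l$ be the Koszul complex whose term in degree $l+j$ is $E^j=\ext^{l-j}\Omega_0\otimes\Sym^jV$. It is acyclic, since $l>q$. Let $J^a$ be the subcomplex of the terms with $j\geq a$, and consider
\[
\kappa^0\colon J^hK^0_l\longrightarrow J^1K^0_l\simeq\ext^l\Omega_0[-l-1].
\]

\begin{lemma}\label{lem:koszul}
If $l\geq2q+2$, then $\kappa^0=0$ in the derived category. If $l=2q+1$, then $\kappa^0$ factors through the projection $J^hK^0_l\to J^hW_l$.
\end{lemma}

\begin{proof}
Let $Z^j\subset E^j$ be the cycles. Then $J^jK^0_l\simeq Z^j[-l-j]$ and $Z^1=E^0$. Up to sign, $\kappa^0$ is the Yoneda product of the $h-1$ extensions
\[
0\to Z^j\to E^j\to Z^{j+1}\to0,\qquad 1\leq j\leq h-1 .
\]
Filter $K^0_l$ decreasingly by the number $b$ of factors in $N_0$. The graded pieces are the complexes $\ext^bN_0\otimes W_{l-b}[-b]$, for $0\leq b\leq q$. They are globally contractible, because $0<l-b<p$.

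So each of our extensions is a strict exact sequence of filtered vector bundles, with a global splitting of the associated graded sequence. Lift this splitting locally to filtered splittings. Their differences form a cocycle which represents the extension and raises the filtration by at least one. Hence $\kappa^0$ is represented by a cocycle with values in the maps $Z^h\to E^0$ which raise the filtration by at least $h-1=l-q-1$.

If $l-q-1>q$, all such maps are zero. If $l-q-1=q$, they factor through the graded piece $b=0$ of $Z^h$. This piece, shifted by $-l-h$, is quasi-isomorphic to $J^hW_l$.
\end{proof}

We return to the notation of \S\ref{sec:3}.

\begin{lemma}\label{lem:birational}
Let $\Sigma\subset Y^\circ$ be an integral closed subscheme, birational over $U$. Let $\bar\Omega^\bullet$ be the image of $\Omega^\bullet_{Y^\circ}$ in the rational forms on $\Sigma$. For every bounded complex $G$ of vector bundles on $U'$, the pull-back
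\[
H^\bullet(U,\Omega^\bullet_U\otimes G)\longrightarrow H^\bullet(\Sigma,\bar\Omega^\bullet\otimes G)
\]
is injective, the tensor products being taken over $\cO_{U'}$.
\end{lemma}

\begin{proof}
The subscheme $\Sigma$ has codimension $d$. Its cycle class $[\Sigma]$ is a section of the local cohomology sheaf $\mathcal H^d_\Sigma(\Omega^d_Y)$, see \cite[\S3.1]{CR}. The sheaves $\mathcal H^i_\Sigma(\Omega^j_Y)$ vanish for $i<d$. For $i=d$, their sections are determined at the generic point of $\Sigma$.

At that point, $[\Sigma]$ is the class of $\dlog s_1\wedge\dots\wedge\dlog s_d$, for local equations $s_i$ of $\Sigma$. It is closed, and it is killed by the $s_i$ and the $\dd s_i$. So the product with $[\Sigma]$ defines an $R$-linear morphism
\[
\bar\Omega^\bullet\longrightarrow\mathcal H^d_\Sigma(\Omega_Y^{\bullet+d})\longrightarrow\Omega^\bullet_{Y^\circ}[2d]
\]
in the derived category. We compose it with the fibre integration $R\pi_*\Omega^\bullet_{Y^\circ}[2d]\to\Omega^\bullet_U$. By the projection formula, the result, precomposed with the pull-back, is the multiplication by $\pi_*[\Sigma]\in H^0(U,\Omega_U^\bullet)$. This function equals $1$ at the generic point of $U$, hence everywhere.
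\end{proof}

\begin{thebibliography}{CLLPT}
\small
\bibitem[Bar]{Bar} P.~P. Barbassa, \emph{Baum-Bott residues and rational equivalence}, arXiv:2611.36300.
\bibitem[BB]{BB} P. Baum and R. Bott, \emph{Singularities of holomorphic foliations}, J. Differential Geom. 7 (1972), 279--342.
\bibitem[Bo1]{Bo1} R. Bott, \emph{A residue formula for holomorphic vector-fields}, J. Differential Geom. 1 (1967), 311--330.
\bibitem[Bo2]{Bo2} R. Bott, \emph{Lectures on characteristic classes and foliations}, Lecture Notes in Math. 279, Springer, 1972, 1--94.
\bibitem[BS]{BS} J.-P. Brasselet and T. Suwa, \emph{Nash residues of singular holomorphic foliations}, Asian J. Math. 4 (2000), 37--50.
\bibitem[CLLPT]{CLLPT} D. Cerveau, A. Lins Neto, F. Loray, J.~V. Pereira and F. Touzet, \emph{Complex codimension one singular foliations and Godbillon--Vey sequences}, Mosc. Math. J. 7 (2007), 21--54.
\bibitem[CR]{CR} A. Chatzistamatiou and K. R\"ulling, \emph{Higher direct images of the structure sheaf in positive characteristic}, Algebra Number Theory 5 (2011), 693--775.
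\bibitem[Co]{Co} B. Conrad, \emph{Grothendieck duality and base change}, Lecture Notes in Math. 1750, Springer, 2000.
\bibitem[CSe]{CSe} M. Corr\^ea and J. Seade, \emph{Transverse analytic envelopes and the Baum--Bott rationality conjecture}, arXiv:2609.05197.
\bibitem[CSu]{CSu} M. Corr\^ea and T. Suwa, \emph{On functoriality of Baum--Bott residues}, arXiv:2501.15133.
\bibitem[DI]{DI} P. Deligne and L. Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. 89 (1987), 247--270.
\bibitem[Du]{Du} J.~L. Dupont, \emph{Simplicial de Rham cohomology and characteristic classes of flat bundles}, Topology 15 (1976), 233--245.
\bibitem[Ei]{Ei} D. Eisenbud, \emph{Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. 260 (1980), 35--64.
\bibitem[Ja]{Ja} N. Jacobson, \emph{Galois theory of purely inseparable fields of exponent one}, Amer. J. Math. 66 (1944), 645--648.
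\bibitem[Ka1]{Ka1} N. Katz, \emph{Nilpotent connections and the monodromy theorem}, Publ. Math. IH\'ES 39 (1970), 175--232.
\bibitem[Ka2]{Ka2} N. Katz, \emph{Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration)}, Invent. Math. 18 (1972), 1--118.
\bibitem[KLW]{KLW} L. Kaufmann, R. L\"ark\"ang and E. Wulcan, \emph{Baum-Bott residue currents}, arXiv:2302.08887.
\bibitem[LSZ]{LSZ} G. Lan, M. Sheng and K. Zuo, \emph{Nonabelian Hodge theory in positive characteristic via exponential twisting}, Math. Res. Lett. 22 (2015), 859--879.
\bibitem[LLS]{LLS} C. Laurent-Gengoux, S. Lavau and T. Strobl, \emph{The universal Lie $\infty$-algebroid of a singular foliation}, Doc. Math. 25 (2020), 1571--1652.
\bibitem[LL]{LL} C. Laurent-Gengoux and R. Louis, \emph{The holonomy Lie $\infty$-groupoid of a singular foliation I}, arXiv preprint, 2025.
\bibitem[OV]{OV} A. Ogus and V. Vologodsky, \emph{Nonabelian Hodge theory in characteristic $p$}, Publ. Math. IH\'ES 106 (2007), 1--138.
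\bibitem[Ri]{Ri} G.~S. Rinehart, \emph{Differential forms on general commutative algebras}, Trans. Amer. Math. Soc. 108 (1963), 195--222.
\bibitem[Se]{Se} S. Sert\"oz, \emph{Residues of singular holomorphic foliations}, Compositio Math. 70 (1989), 227--243.
\bibitem[Su]{Su} T. Suwa, \emph{Residues of complex analytic foliation singularities}, J. Math. Soc. Japan 36 (1984), 37--45.
\end{thebibliography}

\end{document}
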